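\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ft}{{\mathbb{F}_2}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ish}{I^\sharp}
\newcommand{\cpb}{\overline{\mathbb{CP}}{}^2}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\fr}{fr}

\begin{document}

\title[Instanton $2$-torsion and non-orientable surfaces]{Instanton $2$-torsion and an adjunction inequality for non-orientable surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use $2$-torsion in framed instanton homology to bound the normal Euler number $e(\Sigma)$ of a closed, possibly non-orientable, surface in a $4$-manifold in terms of $h(\Sigma)=\dim H_1(\Sigma;\mathbb{F}_2)$. First, we show that every simply connected Stein domain $W$ has a constant $C(W)$ such that $e(\Sigma)\le 2h(\Sigma)+C(W)$ for all surfaces in all homology classes. The same holds for every cobordism with $H_1(W;\mathbb{F}_2)=0$ whose map over $\mathbb{C}$ is nonzero. Second, we find the sharp adjunction inequality over $\mathbb{F}_2$, where the usual one is false: a cobordism containing a surface with $e(\Sigma)>2h(\Sigma)$ induces the zero map. This answers a question of Ghosh and Miller Eismeier about the slice genus. Finally, we show that $I^\sharp(S^3_{2g-1}(T_{2,2g+1});\mathbb{Z})$ contains an element of order $2^g$.
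\end{abstract}
\maketitle

\section{Introduction}

\subsection{Statement of results}
This paper applies the $2$-torsion in Kronheimer and Mrowka's framed instanton homology $\ish$ \cite{KM11} to surfaces in $4$-manifolds. By a \emph{surface in $W$} we mean a closed connected surface $\Sigma$, orientable or not, smoothly embedded in the interior of the oriented $4$-manifold $W$. We write $h(\Sigma)=\dim H_1(\Sigma;\ft)$, and we write $e(\Sigma)\in\Z$ for the normal Euler number. For orientable $\Sigma$ these are $2g(\Sigma)$ and $\Sigma\cdot\Sigma$, and the adjunction inequality bounds the second by the first as soon as a gauge-theoretic invariant of $W$ is nonzero. For non-orientable surfaces the model is the inequality
\begin{equation}\label{eq: Whitney}
e(\Sigma)\le 2h(\Sigma),
\end{equation}
which Whitney conjectured for $S^4$ and Massey \cite{Mas69} proved. We show that instanton homology enforces \eqref{eq: Whitney} up to an additive constant over $\C$, and exactly over $\ft$. Below, $\nu\subset W$ denotes the bundle data.

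\begin{thm}\label{thm: main}
Suppose $W$ is a cobordism such that $H_1(W;\ft)=0$ and $\ish(W,\nu;\C)\neq0$ for some $\nu$. Then there is a constant $C(W)$ such that every surface $\Sigma$ in $W$ satisfies
\[e(\Sigma)\le 2h(\Sigma)+C(W).\]
In particular, this holds in every Stein domain $W$ with $H_1(W;\ft)=0$.
\end{thm}

\begin{thm}\label{thm: mod 2}
Suppose a cobordism $W$ contains a surface $\Sigma$ with $e(\Sigma)>2h(\Sigma)$. Then $\ish(W,\nu;\ft)=0$ for every $\nu$.
\end{thm}

A $4$-ball contains surfaces with $e=2h$ for every $h$, so Theorem \ref{thm: mod 2} and the coefficient $2$ in Theorem \ref{thm: main} are optimal. Smoothness is essential. The Milnor fiber of $x^2+y^3+z^7$ is a simply connected Stein domain, and it has a topological $S^2\times S^2$ summand by Freedman's work \cite{Fre82}. It therefore contains locally flat spheres of arbitrarily large square.

Earlier bounds of this kind restrict either the homology class or the manifold. Surfaces that are null-homologous mod $2$ are handled by the $G$-signature theorem \cite{Mas69,Rok71}. Levine, Ruberman and Strle \cite{LRS15} used Heegaard Floer correction terms to treat homology cobordisms and definite manifolds, and Nakamura \cite{Nak15} treated surfaces that are oriented by a nontrivial local system on the $4$-manifold. To our knowledge, Theorem \ref{thm: main} is the first bound that covers all mod $2$ classes in simply connected indefinite manifolds, even for $\Sigma=\mathbb{RP}^2$.

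We expect the same statement for closed manifolds.

\begin{conj}\label{conj: closed}
The conclusion of Theorem \ref{thm: main} holds in every closed simply connected $4$-manifold with $b^+>1$ and nonzero Donaldson invariants.
\end{conj}

We do not prove this conjecture. The framed map of a punctured closed manifold with $b^+>0$ vanishes, so Theorem \ref{thm: main} does not apply. We do have the following evidence.

\begin{cor}\label{cor: K3}
Suppose $R$ is a torus of square zero in a $K3$ surface, and $[R]\neq0$ mod $2$. Then every surface disjoint from $R$ satisfies \eqref{eq: Whitney}.
\end{cor}

Our starting point is the work of Li and Ye \cite{LY24}, continued in \cite{LY25,BLY25}, which shows that $2$-torsion is widespread in instanton homology. They explain in \cite[\S1.1]{LY24} that Bhat's result on the Poincar\'e sphere \cite{Bha23} makes the usual adjunction inequality false over $\ft$, and they suggest that this failure could have applications. Theorem \ref{thm: mod 2} identifies the correct replacement: an orientable surface forces vanishing once $\Sigma\cdot\Sigma>4g(\Sigma)$.

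For a knot $K\subset S^3$, let $d_n=\dim\ish(S^3_n(K);\ft)$. Li and Ye define concordance invariants
\[\nu^{\sharp,\ft}_+(K)=\min\{n\mid d_{k+1}=d_k+1\text{ for all }k\ge n\}\quad\text{and}\quad \nu^{\sharp,\ft}_-(K)=-\nu^{\sharp,\ft}_+(\overline K).\]
The dimension formula of Ghosh and Miller Eismeier \cite{GME25} gives $\nu^{\sharp,\ft}_\pm=M\pm1$ for a concordance homomorphism $M$. They bound $M$ by the clasp number and ask whether $|M(K)|\le4g_4(K)$. For a connected surface $F\subset B^4$ with boundary $K$, let $\fr(F)$ be the framing of $K$ that extends to a nowhere zero normal field on $F$. It is zero when $F$ is orientable.

\begin{cor}\label{cor: knots}
For any such $F$, we have
\[\nu^{\sharp,\ft}_+(K)\le\fr(F)+2b_1(F)+1\quad\text{and}\quad\nu^{\sharp,\ft}_-(K)\ge\fr(F)-2b_1(F)-1.\]
Equivalently, $|M(K)-\fr(F)|\le2b_1(F)$. In particular, $|M(K)|\le 4g_4(K)$.
\end{cor}

This has the same form as the bound of Ozsv\'ath, Stipsicz and Szab\'o for $-4\upsilon(K)$ \cite{OSS17}. Applied to the Seifert surface and the M\"obius band of $T_{2,2g+1}$, it gives $M(T_{2,2g+1})=4g$. Hence the $4g$-trace of this knot has a nonzero map over $\ft$, and Theorem \ref{thm: mod 2} is also optimal for orientable surfaces.

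Theorem \ref{thm: mod 2} gives genus bounds in manifolds whose maps over $\C$ vanish. Here is an example; for other applications of mod $2$ instantons to indefinite manifolds, see \cite{DLM26}.

\begin{cor}\label{cor: trefoil}
Suppose $W$ is a boundary sum of copies of the $1$-trace of the right-handed trefoil, blown up any number of times. Then every surface in $W$ satisfies \eqref{eq: Whitney}.
\end{cor}

The mechanism behind Theorem \ref{thm: main} also produces $2$-torsion of arbitrarily large order.

\begin{thm}\label{thm: torsion}
For every $g\ge1$, the group $\ish(S^3_{2g-1}(T_{2,2g+1});\Z)$ contains an element of order $2^g$.
\end{thm}

\subsection{Strategy of the proof}
A neighborhood of a non-orientable surface has no second rational homology, and we do not show that its invariant over $\C$ vanishes. Instead, we show that a surface with $e-2h$ large forces the invariants of $W$ to be divisible by a large power of $2$. When $b_1(W)=0$, Baldwin and Sivek \cite{BS23} write $\ish(W,\nu;\C)$ as a finite sum of maps $a_\kappa$, indexed by homomorphisms $\kappa:H_2(W;\Z)\to\Z$. Put $\zeta=e^{\pi i/4}$ and $\OO=\Z[\zeta]$. Divisibility will refer to the $\OO$-lattices spanned by instanton homology with $\Z$ coefficients.

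\begin{thm}\label{thm: divisibility}
Suppose $(W,\nu)$ is a cobordism with $H_1(W;\ft)=0$ and $\Sigma$ is a surface in $W$. Then $[\Sigma]$ has a lift $S\in H_2(W;\Z)$ such that, for all $A\in H_2(W;\Z)$ and $j\ge0$, the map
\[\sum_\kappa\zeta^{\kappa(S)}\kappa(A)^j\,a_\kappa\]
is divisible by $(\sqrt2)^{\,e(\Sigma)-2h(\Sigma)}$.
\end{thm}

Both Theorems \ref{thm: mod 2} and \ref{thm: divisibility} are proved by simplifying $\Sigma$. We cut out a neighborhood of a crosscap or a handle, and glue in a cobordism in which its boundary bounds a disk. This creates a new incoming end, and the task is to find a Floer class on that end which reproduces the invariants of $W$. Over $\ft$, a crosscap can be removed at a cost of $2$ in the Euler number. This reduces Theorem \ref{thm: mod 2} to the case of a sphere (\S\ref{sec: mod 2}). Over $\Z$, we remove handles and are left with a projective plane whose core circle bounds a disk (\S\ref{sec: main}). A neighborhood of this configuration is the trace of a torus knot. For such traces we prove the following in \S\ref{sec: torus knots}; the Donaldson series is defined in \S\ref{subsec: series}.

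\begin{prop}\label{prop: torus knots}
Suppose $k\ge1$ and $n\in\Z$. Let $\tau(t)$ be the Donaldson series of the $(n-4k)$-trace of $T_{2,-2k-1}$, with any bundle data. Then $\tau(\pi i/4)$ is divisible by $(\sqrt2)^n$.
\end{prop}

The point $\pi i/4$ is a zero of $\cosh 2t$. This makes $\tau(\pi i/4)$ come from Floer groups on which changing $n$ is an isomorphism over $\Z$, whereas the blow-up formula attaches a factor $\cosh(\pi i/4)=1/\sqrt2$ to each change of $n$.

Two of the ideas have well-known sources. The principle that a handle behaves like a positive double point, as well as a factor $2^g$ in relations among Donaldson invariants, appears in \cite{KM95}. Computing with lens spaces through the blow-up formula, and comparing $\mathbb{RP}^2$ with a sphere of square $-4$, go back to Fintushel and Stern \cite{FS96,FS97}.

\section{Preliminaries}

\subsection{Basic setups}\label{subsec: setups}
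All $3$- and $4$-manifolds are smooth, compact, connected and oriented. Cobordisms have connected ends and carry a framed base arc, which we keep away from all constructions. Capping off $F\subset B^4$ in the $n$-trace of its boundary gives a surface with $e=n-\fr(F)$. The standard M\"obius band of $T_{2,q}$ has $\fr=2q$. Taking the connected sum of $\Sigma$ with a projective plane of Euler number $2$ in a ball changes neither $e-2h$ nor the mod $2$ class. So we may always assume that $h(\Sigma)$ is odd.

We use the conventions of \cite[\S7]{Sca15} and \cite[\S2.1]{LY24}. The group $\ish(Y,\lambda;\Z)$ depends on a closed $1$-manifold $\lambda\subset Y$, and Floer's $\Z/8$-graded group of $Y\#T^3$ consists of two copies of it. Over $\C$ it is identified with the $2$-eigenspace of the point class, as in \cite{BS23}. Bundle data on a cobordism $W$ is a relative mod $2$ cycle $\nu$. Up to isomorphisms of the end groups defined over $\Z$, the induced map depends only on $[\nu]\in H_2(W,\partial W;\ft)$. All our maps and classes are homogeneous for the $\Z/2$-grading, and equations between them are understood up to an overall sign.

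There is a map
\[\ish(Y_1,\lambda_1;\Z)\otimes\ish(Y_2,\lambda_2;\Z)\to\ish(Y_1\#Y_2,\lambda_1\cup\lambda_2;\Z),\]
whose analogue over any field is an isomorphism. It is natural for cobordisms summed along their base arcs; see \cite[\S5]{KM11} and \cite[\S7.7]{Sca15}. We have $\ish(S^3;\Z)=\Z$ and $\ish(S^1\times S^2;\Z)=\Z^2$. If $\lambda$ meets the sphere an odd number of times, then $\ish(S^1\times S^2,\lambda;\Z)=0$, since there are no flat connections.

An element of $\ish(Y,\lambda;\C)$ is \emph{integral} if it lies in the $\OO$-span of the image of $\ish(Y,\lambda;\Z)$. A linear map is \emph{integral} if it preserves integral elements. An element or map $x$ is \emph{divisible by} $c\in\C^\times$ if $x/c$ is integral. Note that $i$ and $\sqrt2$ lie in $\OO$.

\subsection{The Donaldson series}\label{subsec: series}
For $A\in H_2(W;\C)$, consider the formal power series of maps
\[\D(W,\nu;A)=e^{-A\cdot A/2}\sum_{j\ge0}\frac1{j!}\,\ish(W,\nu;\mu(A)^j).\]
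If $V$ has connected boundary, we puncture it, apply this series to the generator of $\ish(S^3)$, and denote the result by $\varphi(V,\nu;A)$. Its constant term $\varphi(V,\nu)$ is defined over $\Z$. The Donaldson series of a knot trace $T$ is $\varphi(T,\nu;tS)$, where $S$ generates $H_2(T;\Z)$. We omit $\nu$ when it is understood.

\begin{lem}[{\cite[Theorem 1.16 and \S\S5--6]{BS23}}]\label{lem: BS}
Suppose $b_1(W)=0$.
\begin{enumerate}[(1)]
\item We have $\D(W,\nu;A)=\sum_\kappa e^{\kappa(A)}a_\kappa$, a finite sum over homomorphisms $\kappa:H_2(W;\Z)\to\Z$.
\item The series vanishes if $W$ contains an oriented surface $R$ with $g(R)\ge1$ and $R\cdot R\ge2g(R)-1$.
\item For the punctured $\cpb$ with exceptional class $E$, the series $\varphi(\,\cdot\,,\nu;tE)$ is $\cosh t$ if $\nu\cdot E$ is even and $\sinh t$ if $\nu\cdot E$ is odd.
\end{enumerate}
\end{lem}

\begin{lem}\label{lem: integrality}
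For any $(W,\nu)$ and $A\in H_2(W;\Z)$, all derivatives of $\D(W,\nu;vA)$ at $v=0$ come from maps defined over $\Z$.
\end{lem}
\begin{proof}
If $\nu\cdot A$ is even, then $\mu(A)$ is the first Chern class of a line bundle pulled back from a surface representing $A$ \cite[\S5.2]{DK90}. Hence $\ish(W,\nu;\mu(A)^j)$ is a signed count of points in moduli spaces cut down by divisors. If $\nu\cdot A$ is odd, add to $A$ the torus in the $T^3$ summand on which the bundle is nontrivial. Its $\mu$-class acts as zero over $\C$, so the map is unchanged. Finally, the derivatives of $e^{-(A\cdot A)v^2/2}$ at $0$ are integers.
\end{proof}

We will often use the following construction. Let $V_1,\dots,V_r$ be disjoint codimension-zero submanifolds with connected boundaries in the interior of $W:Y_0\to Y'$. Removing them, together with arcs joining them to $Y_0$, leaves a cobordism $W^\circ$ from $Y_0\#\partial V_1\#\cdots\#\partial V_r$ to $Y'$. Given cobordisms $G_j:Y_j\to\partial V_j$ with matching bundle data, we glue them to $W^\circ$ and obtain
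\[W^*:Y_0\#Y_1\#\cdots\#Y_r\to Y'.\]
We say that $W^*$ is obtained by \emph{replacing $V_j$ with $G_j$}. For $A_0\in H_2(W^\circ)$ and $A_j\in H_2(G_j)$, the composition law and the K\"unneth formula give
\begin{equation}\label{eq: gluing}
\D\Big(W^*;\sum_{j=0}^r A_j\Big)(y\otimes u_1\otimes\cdots\otimes u_r)=\D(W^\circ;A_0)\Big(y\otimes\bigotimes_{j=1}^r\D(G_j;A_j)u_j\Big).
\end{equation}
The constant term of this formula also holds over $\Z$ and $\ft$. Taking $G_j$ to be the punctured $V_j$ expresses $\D(W)$ in terms of the series $\varphi(V_j)$. In particular, a blow-up multiplies the series by $\cosh t$ or $\sinh t$. Since $\ish(S^3;\Z)$ is torsion-free, Lemma \ref{lem: BS} also has two consequences over $\Z$ and $\ft$: a blow-up with $\nu\cdot E$ even does not change the map, and a $\mathbb{CP}^2$ summand kills it.

\subsection{The exact triangles}\label{subsec: triangles}
Let $Z$ be a $3$-manifold with torus boundary, and let $\lambda\subset Z$ be a closed $1$-manifold. Let $Y_0,Y_1,Y_2$ be the fillings along three slopes which are $\infty,0,1$ for some meridian and longitude, and let $c_i\subset Y_i$ be the cores. The $2$-handle cobordism $W_{ij}:Y_i\to Y_j$ is the union of $Z\times[0,1]$ and a $4$-ball, in whose boundary $c_i\cup c_j$ is a Hopf link. Given $\epsilon_i\in\{0,1\}$, equip $Y_i$ with $\lambda\cup\epsilon_ic_i$. Equip $W_{ij}$ with $\lambda\times[0,1]$ together with the standard disks in the ball bounded by $\epsilon_ic_i$ and $\epsilon_jc_j$. Let $f_{ij}$ be the induced map.

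\begin{lem}\label{lem: triangle}
The following hold over $\Z$ and over any field.
\begin{enumerate}[(1)]
\item If $\epsilon_0+\epsilon_1+\epsilon_2$ is odd, then $f_{01},f_{12},f_{20}$ form an exact triangle.
\item We have $W_{01}\cup W_{12}\cong W_{02}\#\cpb$, with the bundle data of $W_{02}$ plus $(\epsilon_0+\epsilon_1+\epsilon_2)E$. In particular, $f_{12}f_{01}=f_{02}$ if $\epsilon_0+\epsilon_1+\epsilon_2$ is even.
\end{enumerate}
\end{lem}
\begin{proof}
When exactly one $\epsilon_i$ is nonzero, (1) is Floer's triangle \cite[Theorem 2.1]{Sca15}; the bundle data is described in \cite[\S3.4]{LY24}. The case $(1,1,1)$ follows from the case $(1,0,0)$ by adding to $\lambda$ a boundary-parallel curve of the first slope. In (2), the exceptional sphere is the union of the two disks bounded by $c_1$. It has square $-1$ and meets each of the disks bounded by $c_0$ and $c_2$ once.
\end{proof}

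\subsection{Lens spaces and torus knots}\label{subsec: lens}
Let $R_m$ be the disk bundle over $S^2$ with Euler number $-m$, where $m\ge2$. Fix any bundle data $\nu$ on it, and view the punctured $R_m$ as a cobordism from $S^3_m(U)=-\partial R_m$ to $S^3$. For $y\in\ish(S^3_m(U),\partial\nu;\C)$, put
\[\widehat y(s)=\D(R_m,\nu;s[S^2])(y).\]

\begin{lem}\label{lem: lens}
The group $\ish(S^3_m(U),\partial\nu;\Z)$ is free of rank $m$, and $y\mapsto\widehat y$ is injective. Every homogeneous polynomial of degree $m-2$ in $\cosh s$ and $\sinh s$ with integer coefficients equals $\widehat y$ for some class $y$ defined over $\Z$.
\end{lem}
\begin{proof}
By induction, Lemma \ref{lem: triangle} bounds the dimension by $m$ over every field. Embed $R_m$ in $\#^m\cpb$ with $[S^2]=E_1+\cdots+E_m$. We can extend $\nu$ so that it represents any mod $2$ class whose product with $[S^2]$ is $\nu\cdot[S^2]$. The invariants of the complement then realize
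\[\cosh^{m-b}s\,\sinh^bs\qquad\text{for }0\le b\le m,\quad b\equiv\nu\cdot[S^2]\pmod 2.\]
Next, take an extension that is odd on $E_1$ and even on $E_2$. Differentiate the series of the complement once in the direction $E_1-E_2$, which gives a class over $\Z$ by Lemma \ref{lem: integrality}. The derivative of $\sinh(s+v)\cosh(s-v)$ at $v=0$ is $1$, so we realize
\[\cosh^{m-2-b}s\,\sinh^bs\qquad\text{for }0\le b\le m-2,\quad b\not\equiv\nu\cdot[S^2]\pmod2.\]
The two lists contain $m$ linearly independent functions, which proves the first sentence. The second follows from $\cosh^2s-\sinh^2s=1$.
\end{proof}

Let $L$ be the closure of the $2$-braid $\sigma_1^{-1}$, and let $a$ be its axis. Write $Y(n,r)$ for the result of $n$-surgery on $L$ and $r$-surgery on $a$. Attaching the $n$-framed handle along $L$ gives two families of $4$-manifolds.
\begin{itemize}
\item Starting from $S^1\times B^3$, with boundary $Y(\infty,0)$, we obtain a manifold $N(n)$ with boundary $Y(n,0)$. The knot $L$ bounds a M\"obius band with $\fr=-2$ in the complement of $a$. So $N(n)$ is the disk bundle over $\mathbb{RP}^2$ with Euler number $n+2$.
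\item Starting from $B^4$, with boundary $Y(\infty,1/k)$, we obtain a manifold $T(n,k)$ with boundary $Y(n,1/k)$. It is the $(n-4k)$-trace of $T_{2,-2k-1}$.
\end{itemize}
The link $L\cup a=T_{2,-4}$ is symmetric. Hence blowing down a $(-1)$-framed $L$ leaves $a$ unknotted and adds $4$ to its framing. The $2$-handle cobordisms from $Y(-1,0)$ and $Y(-1,1)$ to $Y(-1,\infty)=S^3$ are therefore the punctured $R_4$ and $R_5$. Attaching these handles before the handle along $L$, we find
\begin{equation}\label{eq: decompositions}
N(-1)\cup R_4=\cpb\quad\text{and}\quad T(-1,1)\cup R_5=\cpb\#\cpb.
\end{equation}
The homology classes are determined by their squares. In the first decomposition, the sphere represents $2E$. In the second, the generator of $H_2(T(-1,1))$ and the sphere represent $2E_1+E_2$ and $E_1-2E_2$.

\section{The adjunction inequality in characteristic two}\label{sec: mod 2}
In this section, we prove Theorem \ref{thm: mod 2} and its three corollaries.

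\subsection{Removing a crosscap}
Let $G:Y(0,0)\to Y(\infty,0)=S^1\times S^2$ be the $2$-handle cobordism, with empty bundle data. It is $N(0)\setminus(S^1\times B^3)$ with the opposite orientation. So $L$ bounds a disk in $G$, whose union with the M\"obius band of $L$ has Euler number $-2$.

\begin{lem}\label{lem: crosscap}
Over $\ft$, the class $\varphi(S^1\times B^3)$ lies in the image of $\ish(G)$.
\end{lem}
\begin{proof}
Apply Lemma \ref{lem: triangle} to the slopes $(\infty,-1,0)$ on $L$, with $(\epsilon_0,\epsilon_1,\epsilon_2)=(0,1,0)$. Then $f_{20}=\ish(G)$, and $f_{01}$ sends $\varphi(S^1\times B^3)$ to $y=\varphi(N(-1),\nu)$, where $\nu$ is the cocore. Extend $\nu$ over $R_4$ in \eqref{eq: decompositions}. The resulting cycle meets $\mathbb{RP}^2$ once, so it represents $E$. Hence
\[\widehat y(s)=\sinh2s=2\cosh s\,\sinh s.\]
By Lemma \ref{lem: lens}, the class $y$ is twice a class over $\Z$. It thus vanishes over $\ft$, and exactness gives the result.
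\end{proof}

\noindent{\bf Theorem \ref{thm: mod 2}.} {\it Suppose a cobordism $W$ contains a surface $\Sigma$ with $e(\Sigma)>2h(\Sigma)$. Then $\ish(W,\nu;\ft)=0$ for every $\nu$.}
\begin{proof}
We may assume that $\Sigma$ is non-orientable. It then contains $h=h(\Sigma)$ disjoint M\"obius bands with planar complement. By general position, their tubular neighborhoods $V_j\cong S^1\times B^3$ can be taken disjoint from $\nu$. Each $\partial V_j$ meets $\Sigma$ in the knot $L$. Replace each $V_j$ with $G$ to obtain $W^*$. If $u$ is a preimage given by Lemma \ref{lem: crosscap}, then \eqref{eq: gluing} gives
\[\ish(W;\ft)(y)=\ish(W^*;\ft)(y\otimes u^{\otimes h}).\]
The planar surface and the disks in the copies of $G$ form a sphere in $W^*$ of square $e(\Sigma)-2h>0$. Blow up points of this sphere, with even bundle data, until its square is $1$. The map is unchanged and the cobordism now has a $\mathbb{CP}^2$ summand. Hence $\ish(W^*;\ft)=0$.
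\end{proof}

\subsection{Applications}
\begin{proof}[Proof of Corollary \ref{cor: K3}]
The $K3$ lattice is generated by classes of square $-2$, so one such class $w$ has $w\cdot R$ odd. The degree-zero Donaldson invariant for $w$ is $\pm1$ \cite{Kro91}. Let $N$ be a tubular neighborhood of a surface $\Sigma$ disjoint from $R$. The boundary $\partial N\#T^3$ of $N\natural(R\times D^2)$ is admissible, so the Donaldson invariant is the pairing of the relative invariants of the two sides. The invariant of $N\natural(R\times D^2)$ lies in the image of the map from Floer's group of $T^3$ to that of $\partial N\#T^3$. This map consists of two copies of $\ish(N\setminus B^4)$. If \eqref{eq: Whitney} failed, Theorem \ref{thm: mod 2} would make the Donaldson invariant even.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: knots}]
The $n$-trace of $K$ contains a surface with $e=n-\fr(F)$ and $h=b_1(F)$. For $n>\fr(F)+2b_1(F)$, its maps over $\ft$ vanish by Theorem \ref{thm: mod 2}. The triangle for the slopes $(\infty,n,n+1)$ then gives $d_{n+1}=d_n+1$. This proves the first inequality, and the second follows by taking mirrors.
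\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: trefoil}]
The M\"obius band of the trefoil has $\fr=6$, so $\nu^{\sharp,\ft}_-\ge3$ and $d_1=d_2+1$. By the triangle, the $1$-trace has a nonzero invariant over $\ft$ for some bundle data. So does $W$, by \eqref{eq: gluing}. Now apply Theorem \ref{thm: mod 2}.
\end{proof}

\section{\texorpdfstring{$2$}{2}-torsion in surgeries on torus knots}\label{sec: torus knots}
In this section, we prove Proposition \ref{prop: torus knots} and Theorem \ref{thm: torsion}. Put $t_0=\pi i/4$, so that
\begin{equation}\label{eq: values}
\cosh t_0=\frac1{\sqrt2},\quad\sinh t_0=\frac i{\sqrt2},\quad\cosh2t_0=0,\quad\sinh2t_0=i,\quad\cosh4t_0=-1.
\end{equation}

\subsection{Changing the twisting and the framing}
Let $c_L$ and $c_a$ be the cores of the two surgeries in $Y(n,r)$. For $\delta,\epsilon\in\{0,1\}$, write
\[P_n=\ish\big(Y(n,0),\delta c_L\cup c_a\big)\quad\text{and}\quad Q^\epsilon_{n,k}=\ish\big(Y(n,1/k),\delta c_L\cup\epsilon c_a\big),\]
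leaving $\delta$ out of the notation. For $k\ge1$, the slopes $(0,\frac1k,\frac1{k-1})$ on $a$ give maps
\[\Phi:P_n\to Q^\epsilon_{n,k},\qquad J:Q^\epsilon_{n,k}\to Q^\epsilon_{n,k-1},\qquad J':Q^\epsilon_{n,k}\to Q^{1-\epsilon}_{n,k-1},\]
all preserving $\delta$. Lemma \ref{lem: triangle} says that
\begin{equation}\label{eq: J}
\im\Phi=\ker J\quad\text{and}\quad J'\Phi=\Phi.
\end{equation}
Changing the slope on $L$ from $n$ to $n+1$, with any values of $\delta$ at the two ends, gives maps $H:P_n\to P_{n+1}$ and $H:Q^\epsilon_{n,k}\to Q^\epsilon_{n+1,k}$. Disjoint handle attachments commute, so $H\Phi=\Phi H$.

An \emph{$(n,k)$-series} is a series $\tau(t)=\varphi(T(n,k),\nu;tS)$ with $\partial\nu=\delta c_L\cup\epsilon c_a$. By Lemma \ref{lem: BS}, it is a Laurent polynomial in $e^t$ with coefficients in $Q^\epsilon_{n,k}$. Both classes in $H_2(T(n,k),\partial T(n,k);\ft)$ are represented by such $\nu$, so it suffices to study these series.

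\begin{lem}\label{lem: moves}
Suppose $k\ge1$ and $\tau$ is an $(n,k)$-series.
\begin{enumerate}[(1)]
\item Each map $H:P_n\to P_{n+1}$ is an isomorphism over $\Z$.
\item Each map $\Phi:P_{-1}\to Q^\epsilon_{-1,k}$ is injective over $\C$.
\item We have $J\tau=\cosh(2t)\,\tau_1$ and $J'\tau=\sinh(2t)\,\tau_2$ for some $(n,k-1)$-series $\tau_1$ and $\tau_2$.
\item For one value of $\delta$ on the target, $H\tau=\cosh(t)\,\tau_3$ for an $(n+1,k)$-series $\tau_3$. Every $(n+1,k)$-series arises in this way.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The map $H$ belongs to an exact triangle whose third manifold is $Y(\infty,0)=S^1\times S^2$, with bundle data $c_a$ or $c_a\cup L$. The sphere meets $c_a$ once and $L$ twice, so the third group $P_\infty$ is zero.

(2) By Lemma \ref{lem: lens}, the groups $P_{-1}$, $Q^\epsilon_{-1,1}$ and $Q^\epsilon_{-1,0}$ have dimensions $4$, $5$ and $1$. Exactness gives the case $k=1$. The other cases follow by induction from $J'\Phi=\Phi$.

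For the last two parts, let $\nu_0$ be the following data on $T(n,k)$. On the $2$-handle cobordism it is the data of \S\ref{subsec: triangles}, with $\lambda=\epsilon c_a$ and without $L$ at the incoming end. In $B^4$ it is a surface bounded by $\epsilon c_a$. Any $\nu$ with the same boundary is homologous rel boundary to $\nu_0+\sigma S$ for some $\sigma\in\{0,1\}$.

(3) Attach to $T(n,k)$ the handle that changes the slope on $a$, with outgoing data $\epsilon'c_a$. If we attach it before the handle along $L$, we obtain a punctured $\cpb$. So the union is $T(n,k-1)\#\cpb$. Comparing squares gives $S=S'+2E$, where $S'$ generates $H_2(T(n,k-1))$. Since $P_\infty=0$, the map $J$ is an isomorphism for $n=\infty$, so the data is even on $E$ when $\epsilon'=\epsilon$. Changing $\epsilon'$ adds a cocore, which meets $E$ once. Thus $\nu_0+\sigma S$ becomes $\nu_0+\sigma S'+(\epsilon+\epsilon')E$, and the blow-up formula applies.

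(4) By Lemma \ref{lem: triangle}(2), the union of $T(n,k)$ and the cobordism defining $H$ is $T(n+1,k)\#\cpb$, with $S=S'+E$. If $\delta'$ is the value on the target, then $\nu_0+\sigma S$ becomes $\nu_0+\sigma S'+(\delta+\delta'+\sigma)E$. Given either of $\delta$ and $\delta'$, we choose the other so that the coefficient of $E$ is even.
\end{proof}

\subsection{Divisibility and torsion of large order}
The base of both inductions below is the case $(n,k)=(-1,1)$. Extend the bundle data over $R_5$. By \eqref{eq: decompositions}, a $(-1,1)$-series satisfies
\begin{equation}\label{eq: trefoil series}
\widehat{\tau(t)}(s)=f_1(2t+s)\,f_2(t-2s)\qquad\text{for some }f_1,f_2\in\{\cosh,\sinh\}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop: torus knots}]
Let $\tau$ be an $(n,k)$-series. Since $\cosh2t_0=0$, Lemma \ref{lem: moves}(3) and \eqref{eq: J} give
\[\tau(t_0)=\Phi(\eta)\]
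for some $\eta\in P_n$ with complex coefficients. For $n\le-1$, we prove the stronger claim that $\eta$ is divisible by $(\sqrt2)^n$.

{\bf Case 1.} $n=-1$ and $k=1$. By \eqref{eq: values}, \eqref{eq: trefoil series} and the addition formulas, $\sqrt2\,\widehat{\tau(t_0)}$ is a homogeneous cubic in $\cosh s$ and $\sinh s$ with coefficients in $\Z[i]$. So $\sqrt2\,\tau(t_0)$ is integral by Lemma \ref{lem: lens}. The three groups in the triangle containing $\Phi$ and $J$ are free over $\Z$, and the triangle stays exact after tensoring with $\OO$. Hence $\sqrt2\,\tau(t_0)$ has an integral preimage under $\Phi$. By injectivity, this preimage is $\sqrt2\,\eta$.

{\bf Case 2.} $n=-1$ and $k>1$. Applying $J'$ gives $\Phi(\eta)=i\,\tau_2(t_0)$ for a $(-1,k-1)$-series $\tau_2$. Induction on $k$ and the injectivity of $\Phi$ show that $\sqrt2\,\eta$ is integral.

{\bf Case 3.} $n<-1$. Put $l=-1-n$, and apply Lemma \ref{lem: moves}(4) $l$ times. This gives a $(-1,k)$-series $\tau'$ with
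\[\Phi(H^l\eta)=H^l\tau(t_0)=(\sqrt2)^{-l}\,\tau'(t_0).\]
By the first two cases and the injectivity of $\Phi$ on $P_{-1}$, the class $H^l\eta$ is divisible by $(\sqrt2)^{-l-1}=(\sqrt2)^n$. Since $H^l$ is an isomorphism over $\Z$, the same is true of $\eta$.

{\bf Case 4.} $n>-1$. By Lemma \ref{lem: moves}(4), there is an $(n-1,k)$-series $\tau'$ with $H\tau'=\cosh(t)\,\tau$. Thus $\tau(t_0)=\sqrt2\,H\tau'(t_0)$, and the proposition follows by induction on $n$.
\end{proof}

\noindent{\bf Theorem \ref{thm: torsion}.} {\it For every $g\ge1$, the group $\ish(S^3_{2g-1}(T_{2,2g+1});\Z)$ contains an element of order $2^g$.}
\begin{proof}
Write an $(n,k)$-series as $\sum_je^{jt}b_j$. We claim that, for $n\ge-1$ and $k\ge1$,
\[b_j=0\quad\text{whenever}\quad|j|>2k-n.\]
For $(n,k)=(-1,1)$, this follows from \eqref{eq: trefoil series} and Lemma \ref{lem: lens}. Suppose $n=-1$, $k>1$ and $|j|>2k+1$. Induction and Lemma \ref{lem: moves}(3) give $Jb_j=J'b_j=0$. By \eqref{eq: J}, we have $b_j=\Phi(\eta)$ for a class $\eta$ that is killed by $\Phi:P_{-1}\to Q^{1-\epsilon}_{-1,k-1}$. So $\eta=0$. Finally, multiplication by $\cosh t$ increases the largest $|j|$ by one, so Lemma \ref{lem: moves}(4) gives the induction step in $n$.

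In particular, every $(2g,g)$-series is constant. Proposition \ref{prop: torus knots} now shows that $\varphi(T(2g,g),\nu)$ is divisible by $2^g$ for every $\nu$. Let $K=T_{2,2g+1}$, and consider the exact sequence
\[\ish(S^3_{2g}(K);\Z)\to\ish(S^3;\Z)=\Z\to\ish(S^3_{2g-1}(K);\Z).\]
The first cobordism is the punctured $T(2g,g)$. By \eqref{eq: gluing}, its image lies in $2^g\OO\cap\Z=2^g\Z$. The second map vanishes over $\C$ by Lemma \ref{lem: BS}(2). Its image is therefore a finite cyclic group whose order is divisible by $2^g$.
\end{proof}

\section{Non-orientable surfaces and divisibility by \texorpdfstring{$2$}{2}}\label{sec: main}
In this section, we prove Theorem \ref{thm: divisibility} and deduce Theorem \ref{thm: main}.

\subsection{Removing a handle}
Let $F$ be a torus with one boundary component, and let $V=F\times D^2\cong\natural^2(S^1\times B^3)$. Write $B(\alpha,\beta,n)$ for surgery on the Borromean rings. Then $\partial V=B(0,0,\infty)$. The knot $\partial F\times\{0\}$ is the third component, and its genus-one Seifert surface in the complement of the other two is a copy of $F$ pushed into $\partial V$. Let
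\[G_{\alpha\beta}:B(\alpha,\beta,5)\to B(\alpha,\beta,\infty)\]
be the $2$-handle cobordism. The third component bounds a disk in $G_{\alpha\beta}$. Together with the Seifert surface, this disk forms a class $\Theta$ of square $-5$.

Changing the first two slopes from $0$ to $1$ gives a map $\pi:\ish(\partial V;\C)\to\ish(S^3;\C)$. These two handles cancel the $1$-handles of $V$, so $\pi(\varphi(V))=1$. By the triangle for the unknot and the K\"unneth formula, $\ker\pi$ is spanned by invariants of the manifolds obtained from $V$ by surgery on one or both core circles.

\begin{lem}\label{lem: handle}
Suppose $f_1,f_2\in\{\cosh,\sinh\}$. There are bundle data $\nu$ on $G_{00}$, disjoint from $\partial V$, and a class $u\in\ish(B(0,0,5),\partial\nu;\Z)$ such that
\[\D(G_{00},\nu;t\Theta)(u)\equiv f_1(2t)f_2(t)\,\varphi(V)\pmod{\ker\pi}.\]
\end{lem}
\begin{proof}
On each $G_{\alpha\beta}$, let $\nu$ be empty if $f_2=\cosh$, and the core of the handle if $f_2=\sinh$. In $B(1,1,\infty)=S^3$ the third component is the right-handed trefoil, so $G_{11}$ is the punctured $T(-1,1)$. In \eqref{eq: decompositions} we have $\Theta=2E_1+E_2$. We can extend $\nu$ over $R_5$ with either parity on $E_1$, since adding the sphere of $R_5$ changes this parity. So we can choose the extension such that $u_{11}=\varphi(R_5)$ satisfies
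\[\D(G_{11};t\Theta)(u_{11})=f_1(2t)f_2(t).\]
Handles attached along different components commute. It thus suffices to lift $u_{11}$ through the maps
\begin{equation}\label{eq: lift}
\ish(B(0,0,5);\Z)\to\ish(B(0,1,5);\Z)\to\ish(B(1,1,5);\Z),
\end{equation}
where we suppress the bundle data.

We show that both maps are surjective. They lie in triangles for the slopes $(\infty,0,1)$, with $(\epsilon_0,\epsilon_1,\epsilon_2)=(1,0,0)$. The next maps in these triangles are the case $n=5$ of
\[\partial_n:\ish(B(0,1,n))\to\ish(B(0,\infty,n))\quad\text{and}\quad\partial_n':\ish(B(1,1,n))\to\ish(B(\infty,1,n)).\]
For $n=\infty$, the first two components form an unlink, and both maps vanish over $\C$ by a dimension count. Hence
\[\D(G_{0\infty};t\Theta)\circ\partial_5=\partial_\infty\circ\D(G_{01};t\Theta)=0,\]
and likewise $\D(G_{\infty1};t\Theta)\circ\partial_5'=0$.

The cobordism $G_{\infty1}$ is the punctured $R_5$, and $G_{0\infty}$ is its sum with the product cobordism of $S^1\times S^2$. The extra bundle data from the triangle is an unsurgered Borromean component. It bounds a surface in the complement of the other two, so it does not change the bundles. By Lemma \ref{lem: lens}, both $\D(G_{0\infty};t\Theta)$ and $\D(G_{\infty1};t\Theta)$ are injective as maps to power series in $t$. Thus $\partial_5$ and $\partial_5'$ vanish over $\C$. Their targets are torsion-free, by the same lemma and the K\"unneth formula. So they vanish over $\Z$, and the maps in \eqref{eq: lift} are surjective.
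\end{proof}

The next lemma will let us ignore the terms in $\ker\pi$.

\begin{lem}\label{lem: loops}
Suppose $b_1(W)=0$, and $W'$ is obtained from $W$ by surgery on a nonempty collection of circles. Then $\D(W',\nu';\,\cdot\,)=0$ for every $\nu'$.
\end{lem}
\begin{proof}
We have $b_1(W')=0$. Let $P$ be the belt sphere of one of the surgeries. A multiple of its circle bounds in $W$, so $P$ has intersection number $d>0$ with some oriented surface $R$ in $W'$. After adding tubes, we may assume that $g(R)\ge1$ and that $R$ meets $P$ in exactly $d$ points. Resolving the union of $R$ with $l$ parallel copies of $P$ gives a surface of genus $g(R)+l(d-1)$ and square $R\cdot R+2ld$. For large $l$, Lemma \ref{lem: BS}(2) applies.
\end{proof}

\subsection{Proofs of the main theorems}
\begin{proof}[Proof of Theorem \ref{thm: divisibility}]
We may assume that $h=h(\Sigma)=2g+1$. Write $e=e(\Sigma)$. We must show that all derivatives of
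\begin{equation}\label{eq: target}
v\longmapsto\D(W,\nu;t_0S+vA)=\sum_\kappa\zeta^{\kappa(S)}e^{v\kappa(A)}a_\kappa
\end{equation}
at $v=0$ are divisible by $(\sqrt2)^{e-2h}$.

{\bf Step 1.} We construct $S$. Let $\gamma\subset\Sigma$ be the core of a M\"obius band with orientable complement. Then $2[\gamma]=0$ in $H_1(\Sigma;\Z)$. Since $H_1(W;\Z)$ has odd order, $\gamma$ is null-homologous in $W$. The kernel of $H_1(W\setminus\Sigma)\to H_1(W)$ is generated by a meridian, so some push-off of $\gamma$ is null-homologous in the exterior of $\Sigma$. Hence $\gamma$ bounds a connected oriented embedded surface $\Delta$, which is normal to $\Sigma$ along $\gamma$ and otherwise disjoint from it. Let $g'$ be its genus. The surface $\Sigma$ cut along $\gamma$, together with two copies of $\Delta$, is an integral cycle. Let $S$ be its class, which reduces to $[\Sigma]$ mod $2$.

{\bf Step 2.} We remove the handles. Choose $g$ disjoint punctured tori in $\Sigma\setminus\gamma$ and $g'$ disjoint punctured tori in the interior of $\Delta$. Let $V_j$ be thin tubular neighborhoods of them, disjoint from $\nu$. Replace each $V_j$ with $G_{00}$. Use the bundle data and the class $u_j$ of Lemma \ref{lem: handle}, with
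\[(f_1,f_2)=(\sinh,\cosh)\ \text{ for the tori in }\Sigma,\qquad(f_1,f_2)=(\cosh,\sinh)\ \text{ for the tori in }\Delta.\]
Replacing the punctured tori by disks turns $\Sigma$ into a projective plane $\Sigma^*$ with $e(\Sigma^*)=e-5g$, and turns $\Delta$ into a disk. Now blow up $b$ points of this disk, with odd bundle data on each exceptional sphere. Call the resulting disk $\Delta^*$ and the resulting cobordism $W^*$.

The $4$-ball $\Delta^*\times D^2$ meets $\Sigma^*$ in a M\"obius band in its boundary, whose core is the unknot $\partial\Delta^*\times\{0\}$. The boundary of this band is $T_{2,-2k-1}$ for some $k\in\Z$, and the rest of $\Sigma^*$ is the core of a $2$-handle. The framing of this handle is $e(\Sigma^*)-2(2k+1)$. So a regular neighborhood of $\Sigma^*\cup\Delta^*$ is the trace
\[T=T(n,k),\qquad n=e-5g-2.\]
Push the punctured tori into the $\partial V_j$, and thereby regard $S$ as a class in $W^\circ$. With suitable orientations, the generator of $H_2(T)$ is
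\[S^*=S+\sum_{\text{tori in }\Sigma}\Theta_j+2\sum_{\text{tori in }\Delta}\Theta_j+2\sum_{l=1}^bE_l.\]
Each blow-up lowers $S^*\cdot S^*=n-4k$ by $4$ and leaves $n$ unchanged. We take $b$ large enough that $k\ge1$.

Represent $A$ by a surface in $W^\circ$. Let $y$ be an integral class on the incoming end of $W$, and put $y^*=y\otimes\bigotimes_ju_j$. Apply \eqref{eq: gluing} and Lemma \ref{lem: handle}. Every term with a factor in $\ker\pi$ vanishes by Lemma \ref{lem: loops}, and the remaining term reassembles $W$. Thus
\begin{equation}\label{eq: comparison}
\D(W^*;tS^*+vA)(y^*)=\rho(t)\,\D(W;tS+vA)(y),
\end{equation}
where
\[\rho(t)=(\sinh2t\,\cosh t)^g\,(\cosh4t\,\sinh2t)^{g'}\,(\sinh2t)^b.\]
By \eqref{eq: values}, the number $\rho(t_0)$ is $(\sqrt2)^{-g}$ times a power of $i$. Its divisibility is therefore independent of $g'$ and $b$, over which we have no control.

{\bf Step 3.} Suppose $A\cdot S=0$. Then $A\cdot S^*=0$. The exact sequence
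\[H_2(W^*\setminus T)\to H_2(W^*)\to H^2(T)\]
shows that $A$ comes from an integral class in the complement of $T$. Cutting out $T$, we obtain
\begin{equation}\label{eq: cut}
\D(W^*;tS^*+vA)(y^*)=\D(W^*\setminus T;vA)\big(y^*\otimes\tau(t)\big),
\end{equation}
where $\tau$ is the Donaldson series of $T$. In \eqref{eq: comparison} and \eqref{eq: cut}, the coefficient of each power of $v$ is a Laurent polynomial in $e^t$, so we may set $t=t_0$. By Proposition \ref{prop: torus knots} and Lemma \ref{lem: integrality}, all $v$-derivatives of \eqref{eq: cut} at $(t_0,0)$ are divisible by $(\sqrt2)^n$. Dividing by $\rho(t_0)$, we find that the derivatives of \eqref{eq: target} are divisible by
\[(\sqrt2)^{n+g}=(\sqrt2)^{e-4g-2}=(\sqrt2)^{e-2h}.\]

{\bf Step 4.} Suppose $A\cdot S=m$ is arbitrary. Blow up a point of $\Sigma\setminus\gamma$, with even bundle data. This lowers $e$ by one and replaces $S$ by $S+E$, which is orthogonal to $A+mE$. Step 3 applies to the function
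\[\D\big(W\#\cpb;t_0(S+E)+v(A+mE)\big)=\frac{\cosh mv+i\sinh mv}{\sqrt2}\;\D(W;t_0S+vA),\]
and shows that its derivatives at $0$ are divisible by $(\sqrt2)^{e-2h-1}$. The function $\cosh mv+i\sinh mv$ has value $1$ at $0$, and all its derivatives there lie in $\OO$. The same then holds for its reciprocal. The Leibniz rule completes the proof.
\end{proof}

\noindent{\bf Theorem \ref{thm: main}.} {\it Suppose $W$ is a cobordism such that $H_1(W;\ft)=0$ and $\ish(W,\nu;\C)\neq0$ for some $\nu$. Then there is a constant $C(W)$ such that every surface $\Sigma$ in $W$ satisfies $e(\Sigma)\le 2h(\Sigma)+C(W)$. In particular, this holds in every Stein domain $W$ with $H_1(W;\ft)=0$.}
\begin{proof}
The set of $\kappa$ with $a_\kappa\ne0$ is finite and nonempty. List it as $\kappa_0,\dots,\kappa_r$, and choose $A\in H_2(W;\Z)$ on which these homomorphisms take distinct values. Put
\[p(x)=\prod_{l=1}^r\big(x-\kappa_l(A)\big)\in\Z[x].\]
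The map $p(\kappa_0(A))\,a_{\kappa_0}$ is nonzero and does not depend on any surface. The integral maps form a finitely generated free $\OO$-module. So there is an integer $C(W)$ such that this map is not divisible by $(\sqrt2)^j$ for any $j>C(W)$.

Given $\Sigma$, Theorem \ref{thm: divisibility} provides a class $S$ for which
\[\sum_\kappa\zeta^{\kappa(S)}p(\kappa(A))\,a_\kappa=\zeta^{\kappa_0(S)}\,p(\kappa_0(A))\,a_{\kappa_0}\]
is divisible by $(\sqrt2)^{e(\Sigma)-2h(\Sigma)}$. Since $\zeta$ is a unit, $e(\Sigma)-2h(\Sigma)\le C(W)$.

Finally, let $W$ be a Stein domain, and view $W\setminus B^4$ as a cobordism from $-\partial W$ to $-S^3$. Baldwin and Sivek \cite{BS18} proved that its map over $\C$ sends the contact class of $\partial W$ to the contact class of the standard $S^3$, which is nonzero. (See \cite[\S2.1]{LY24} for the identification of their groups and maps with the framed ones.) So the first part of the theorem applies.
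\end{proof}

\begin{thebibliography}{GME25}

\bibitem[Bha23]{Bha23} D.~Bhat, \emph{Surgery exact triangles in instanton theory}, arXiv:2311.04242.

\bibitem[BLY25]{BLY25} D.~Bhat, Z.~Li, and F.~Ye, \emph{Instanton $2$-torsion and fibered knots}, arXiv:2512.24206.

\bibitem[BS18]{BS18} J.~A. Baldwin and S.~Sivek, \emph{Stein fillings and $SU(2)$ representations}, Geom. Topol. \textbf{22} (2018).

\bibitem[BS23]{BS23} J.~A. Baldwin and S.~Sivek, \emph{Instantons and L-space surgeries}, J. Eur. Math. Soc. \textbf{25} (2023).

\bibitem[DK90]{DK90} S.~K. Donaldson and P.~B. Kronheimer, \emph{The geometry of four-manifolds}, Oxford University Press, 1990.

\bibitem[DLM26]{DLM26} A.~Daemi, X.~Liu, and M.~Miller Eismeier, \emph{Instantons, indefinite $4$-manifolds, and Dehn surgery}, arXiv:2608.27904.

\bibitem[Fre82]{Fre82} M.~H. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982).

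\bibitem[FS96]{FS96} R.~Fintushel and R.~J. Stern, \emph{The blowup formula for Donaldson invariants}, Ann. of Math. \textbf{143} (1996).

\bibitem[FS97]{FS97} R.~Fintushel and R.~J. Stern, \emph{Rational blowdowns of smooth $4$-manifolds}, J. Differential Geom. \textbf{46} (1997).

\bibitem[GME25]{GME25} S.~Ghosh and M.~Miller Eismeier, \emph{Framed instanton homology and Fr{\o}yshov's $q_3$ invariant}, arXiv:2511.18885.

\bibitem[KM95]{KM95} P.~B. Kronheimer and T.~S. Mrowka, \emph{Gauge theory for embedded surfaces, II}, Topology \textbf{34} (1995); \emph{Embedded surfaces and the structure of Donaldson's polynomial invariants}, J. Differential Geom. \textbf{41} (1995).

\bibitem[KM11]{KM11} P.~B. Kronheimer and T.~S. Mrowka, \emph{Khovanov homology is an unknot-detector}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{113} (2011).

\bibitem[Kro91]{Kro91} P.~B. Kronheimer, \emph{Instanton invariants and flat connections on the Kummer surface}, Duke Math. J. \textbf{64} (1991).

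\bibitem[LRS15]{LRS15} A.~S. Levine, D.~Ruberman, and S.~Strle, \emph{Nonorientable surfaces in homology cobordisms}, Geom. Topol. \textbf{19} (2015).

\bibitem[LY24]{LY24} Z.~Li and F.~Ye, \emph{$2$-torsion in instanton Floer homology}, arXiv:2405.16252.

\bibitem[LY25]{LY25} Z.~Li and F.~Ye, \emph{Instanton $2$-torsion and Dehn surgeries}, arXiv:2508.03394.

\bibitem[Mas69]{Mas69} W.~S. Massey, \emph{Proof of a conjecture of Whitney}, Pacific J. Math. \textbf{31} (1969).

\bibitem[Nak15]{Nak15} N.~Nakamura, \emph{$\mathrm{Pin}^-(2)$-monopole invariants}, J. Differential Geom. \textbf{101} (2015).

\bibitem[OSS17]{OSS17} P.~Ozsv\'ath, A.~Stipsicz, and Z.~Szab\'o, \emph{Unoriented knot Floer homology and the unoriented four-ball genus}, Int. Math. Res. Not. (2017).

\bibitem[Rok71]{Rok71} V.~A. Rokhlin, \emph{Two-dimensional submanifolds of four-dimensional manifolds}, Funct. Anal. Appl. \textbf{5} (1971).

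\bibitem[Sca15]{Sca15} C.~Scaduto, \emph{Instantons and odd Khovanov homology}, J. Topol. \textbf{8} (2015).

\end{thebibliography}

\end{document}
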